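# Regularization by random initial data for the Schrödinger equation with a distributional nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $i\partial_tu=(1-\partial_x^2)u+\nabla\Phi(u)$ on the circle, with a Brownian initial datum and no forcing, has a canonical global flow for every Hölder continuous $\Phi$. The nonlinearity may therefore be a distribution of any regularity above $-1$. The flow is the common limit of all mollified equations and preserves the Gibbs measure. For bounded measurable nonlinearities we also prove pathwise uniqueness among solutions whose laws are dominated by the Gaussian measure. The main tool is an operator-valued averaging estimate that uses neither a filtration nor local non-determinism.

## 1. Introduction

An irregular perturbation can make an ill-posed equation well-posed. For
$$dX_t=b(X_t)\,dt+dW^H_t,$$
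with $W^H$ a fractional Brownian motion, Catellier and Gubinelli [CG] obtained a unique solution for $b\in C^\alpha$, $\alpha>1-\frac1{2H}$. The reason is that $\int b(x+W_t^H)\,dt$ is much smoother in $x$ than $b$. Estimates of this kind are now usually proved with the stochastic sewing lemma [Le], which also gives the range $\alpha>-1$ for the stochastic heat equation [ABLM]. The method needs a filtration. It also needs local non-determinism, that is, fresh randomness at every instant.

Bechtold, Harang and Kern [BHK] extended the method to Gaussian fields with several parameters, and traced the strongest regularization to the boundary values of the field. For the one-dimensional wave equation, random boundary data alone regularize [BHR], because the two families of characteristics supply a filtration. This raises the question of whether random data can regularize a deterministic PDE that offers no such structure.

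We answer it for the Schrödinger equation on $\mathbb T=\mathbb R/2\pi\mathbb Z$,
$$i\partial_tu=(1-\partial_x^2)u+\nabla\Phi(u),\qquad u(0)=\sum_{n\in\mathbb Z}\frac{g_n}{\sqrt{1+n^2}}\,e^{inx}.\tag{1.1}$$
Here $\Phi:\mathbb C\to\mathbb R$, and the real and imaginary parts of the $g_n$ are independent standard Gaussians. We write $\mu$ for the law of this datum. Propagation is instantaneous and all the randomness is present at time zero, so even the linear solution is perfectly predictable. There are two main results.

- **Theorem 13.** If $\Phi$ is uniformly $\beta$-Hölder for some $\beta>0$, then (1.1) has a global flow, defined $\mu$-almost everywhere. It depends continuously on $\Phi$, is the limit of the classical flows under any mollification, and preserves the Gibbs measure.
- **Theorem 14.** If $\nabla\Phi$ is bounded and measurable, every solution whose laws are dominated by $\mu$ is given by this flow.

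Examples are $\nabla\Phi(u)=\pm|u|^{\beta-2}u$ with $0<\beta\le1$, and gradients of nowhere differentiable Weierstrass functions. Without randomness, uniqueness already fails for Hölder continuous $\nabla\Phi$ (Example 17).

Gibbs measures for Schrödinger equations go back to [LRS, Bo94]. The probabilistic Cauchy theory that followed, for instance [BT, DNY], treats rough data with regular nonlinearities. The recent non-algebraic theory of Luo [Lu] concerns $|u|^au$ with $a>0$, which is still $C^1$. The closest result for rough nonlinearities is due to Ammari, Farhat and Sohinger [AFS]. It gives almost sure existence when $\Phi$ is Lipschitz, but no uniqueness.

Our uniqueness class is modelled on that of DiPerna and Lions [DL]. The version of their theory on Wiener space [AF] requires a Sobolev vector field with values in the Cameron–Martin space, and does not apply here. In finite dimensions, averaging was used to weaken the Sobolev assumption for Hamiltonian systems in [CJ]. Other regularization results for dispersive or infinite-dimensional equations put the noise into the equation itself [ChG, ABGS]. We know of no earlier uniqueness theorem for (1.1) with a general non-Lipschitz nonlinearity.

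### Sketch of main ideas

Stability of (1.1) is governed by the linear Schrödinger equation with potential $D^2\Phi(u)$. The part of $D^2\Phi$ at frequency $k$ has size $k^{2-\beta}$. Theorem 4 shows that testing it against two arbitrary free waves gains almost $k^{-2}$. The contributions of all scales are then summable for every $\beta>0$.

The difficulty is that the estimate is needed along the nonlinear solution. By invariance of the Gibbs measure, this solution is Gaussian at each single time, up to a density. We integrate by parts at time $t$, and carry the resulting derivative back to time zero with the linearized flow. That flow is a bounded operator and can be factored out. What remains is an average of the same type with one more free wave in it. Once three waves stand on one side, lattice point counting closes the recursion. Only the first derivative of the flow enters, and it is controlled by the same estimate on shorter intervals.

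Several ingredients are borrowed. The trace computation follows the proof of the noncommutative Khintchine inequality by Gaussian integration by parts [vH]. Flattening tensors and separating their paired indices is as in [DNY]. The counting bound is from [Bo93], restarting by invariance is from [Bo94], and self-improving stochastic domination is from [EKY]. The new step is the integration by parts along the flow.

### Organization of the paper

Section 2 introduces the truncated equations and the averaging norm. Section 3 proves the averaging estimate, and Section 4 the convergence of the truncated flows. Section 5 contains the two main theorems. Section 6 discusses what remains open.

## 2. Preliminaries on the truncated equations

### 2.1. Notation

The circle carries normalized Lebesgue measure. We identify $\mathbb C$ with $\mathbb R^2$ and view $L^2=L^2(\mathbb T;\mathbb C)$ as a real Hilbert space. Its norm, and all operator norms, are written $\|\cdot\|$.

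- $L=1-\partial_x^2$, $\omega_n=1+n^2$ and $U_t=e^{-itL}$.
- $\Pi_m$ projects onto the frequencies $|n|\le m$, and $\Pi_B$ onto a set $B$ of frequencies.
- $z^+=z$ and $z^-=\bar z$. Thus $Df(z)h=\sum_\pm\partial^\pm f(z)h^\pm$, with $\partial^\pm$ the Wirtinger derivatives.
- The letters $k,N$ denote powers of two, and $N$ is large.

Fix $\beta\in(0,1)$, $T\ge1$ and $A<\infty$, and assume
$$\Phi(0)=0,\qquad[\Phi]_\beta:=\sup_{0<|z-z'|\le1}\frac{|\Phi(z)-\Phi(z')|}{|z-z'|^\beta}\le A .$$
Constants depend on $\Phi$ only through $\beta$ and $A$, and may depend on $T$. Let $\Phi=\sum_{k\ge1}\Phi_k$ be a radial Littlewood–Paley decomposition, and put $b_k=\nabla\Phi_k$. Then
$$\|D^mb_k\|_\infty\lesssim_m k^{m+1-\beta},\qquad m\ge0.\tag{2.1}$$

Let $\mathcal S_k$ be the set of $f:\mathbb R^2\to\mathbb C$ with $\|f\|_\infty\le1$ and spectrum in $\{k/2\le|\xi|\le2k\}$. If $\gamma_s$ is the centred Gaussian density of covariance $s\,\mathrm{Id}$, then by [BCD, Lemmas 2.1 and 2.4]
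$$\|Df\|_\infty\lesssim k,\qquad\|f*\gamma_s\|_\infty\lesssim e^{-ck^2s},\qquad f\in\mathcal S_k.\tag{2.2}$$

We also use the Gaussian Poincaré inequality [Pi]. For a Hilbert-valued $C^1$ function $X$ of finitely many independent standard Gaussians and $2\le m<\infty$,
$$\|X-\mathbb EX\|_{L^m}\lesssim_m\Big\|\Big(\sum_a\|\partial_aX\|^2\Big)^{1/2}\Big\|_{L^m}.\tag{2.3}$$

### 2.2. Truncated flows

For $\theta\in[0,1]$ put
$$\Phi^{N,\theta}=\Phi_{\le N}+\theta\Phi_{2N},\qquad\Lambda^{N,\theta}=(1-\theta)\Pi_{N^{20}}+\theta\,\Pi_{(2N)^{20}} .$$
When $(N,\theta)$ is fixed, we write $b=\nabla\Phi^{N,\theta}$ and $\Lambda=\Lambda^{N,\theta}$. Let $\Psi^{N,\theta}_t$ be the flow on $L^2$ of
$$i\partial_tu=Lu+\Lambda b(\Lambda u).\tag{2.4}$$
We omit $\theta$ when it is zero, so that $\Psi^{N,1}=\Psi^{2N}$.

Equation (2.4) is a finite-dimensional Hamiltonian system together with a linear evolution of the other modes. It therefore preserves the probability measure
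$$\rho^{N,\theta}\propto e^{-W}\mu,\qquad W(u)=\int_{\mathbb T}\Phi^{N,\theta}(\Lambda u)\,dx .$$
Since $|W(u)|\lesssim1+\|u\|$, the Cauchy–Schwarz inequality gives, for all Borel sets $E$ and all $t$,
$$\rho^{N,\theta}(E)\lesssim\mu(E)^{1/2},\qquad\mu(E)\lesssim\rho^{N,\theta}(E)^{1/2},\qquad\mu(\Psi^{N,\theta}_t\in E)\lesssim\mu(E)^{1/4}.\tag{2.5}$$

**Definition 1.** A family of laws on $L^2$ is *dominated* if there are $C,c>0$ such that each of them gives every Borel set $E$ mass at most $C\mu(E)^c$.

An event holds *with overwhelming probability* if, for every $D$, it fails with probability at most $C_DN^{-D}$, uniformly in the other parameters. We write $X\prec Y$ if, for every $\epsilon>0$, the bound $X\le N^\epsilon Y$ holds with overwhelming probability.

Laws whose densities are bounded in $L^q(\mu)$ for some $q>1$ are dominated. A statement $X\prec Y$ that holds for $u(0)\sim\mu$ holds for every dominated law of $u(0)$. By (2.5), it is equivalent to the same statement under $\rho^{N,\theta}$. Such statements survive unions of polynomially many events. If $0\le X\le N^C$ and $Y\ge N^{-C}$ is deterministic, then $X\prec Y$ means that $\|X\|_{L^m}\lesssim_{m,\epsilon}N^\epsilon Y$ for all $m$ and $\epsilon$.

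For solutions of (2.4) and Fourier multipliers $0\le\Gamma\le\Lambda$ we have
$$\sup_{t\le T}\|u(t)\|_{H^{1/3}}\prec1,\qquad\|\Gamma u\|_{\mathrm{Lip}([0,T]\times\mathbb T)}\prec N^{50}.\tag{2.6}$$
The Lipschitz norm includes the supremum norm. The first bound holds at fixed times by invariance. It extends to all times through a net, since $U_{-t}u(t)$ is $CN^8$-Lipschitz in $H^{1/3}$. The second bound follows from the first and from (2.4).

### 2.3. The averaging norm

**Definition 2.** For an interval $J$ with $|J|\le1$ and $F\in L^2(J\times\mathbb T)$, let
$$\|F\|_J=\sup\Big|\int_J\int_{\mathbb T}e^{i\sigma t}F\,(U_t\phi)^\pm(U_t\psi)^\pm\,dx\,dt\Big| .$$
The supremum is over $\sigma\in\mathbb Z$, unit vectors $\phi,\psi\in L^2$, and all four choices of signs. For matrix-valued $F$ we take the maximum over the entries. For any interval $I$, let $\|F\|^*_I$ be the supremum of $\|F\|_J$ over $J\subset I$ with $|J|\le1$. We write $\|F\|^*=\|F\|^*_{[0,T]}$.

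This norm is subadditive when $J$ is split, and
$$\|F\|_J\le|J|\,\|F\|_\infty,\qquad\|F\|_J\lesssim\|F\|_{L^2(J\times\mathbb T)},\qquad\Big\|\int_Je^{i\sigma t}U_{-t}F\,dt\Big\|\le\|F\|_J .\tag{2.7}$$
The second bound is Zygmund's inequality $\|U_t\phi\|_{L^4([0,2\pi]\times\mathbb T)}\lesssim\|\phi\|$, see [Zy]. The third follows by taking $\phi=1$.

Let $\varphi_\ell(t)=\cos\ell t+\sin\ell t$ for $\ell\in\mathbb Z$. These functions form an orthogonal basis on a period. Let $\mathbb A(J)$ be the space of vector-valued functions $y=\sum_\ell\varphi_\ell y_\ell$ on $J$, with norm $\inf\sum_\ell\|y_\ell\|$. For a real $2\times2$ matrix field $V(t,x)$, put $\mathbf V(t)=-iU_{-t}\Lambda V(t)\Lambda U_t$.

**Lemma 3.** (a) For every $C_0$ there are $k_*$ and $C$ with the following property. Let $I=[s,s']\subset[0,T]$ and $k_0\ge k_*$. Let $V=\sum_kV_k$ be a finite sum with
$$\|V_k\|_\infty\le C_0k^2\ \text{ for all }k,\qquad\|V_k\|_I^*\le C_0k^{-\beta/2}\ \text{ for }k>k_0 .$$
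If $i\partial_tw=Lw+\Lambda V\Lambda w+\Lambda g+g'$ on $I$, then for every $Q\ge2$
$$\sup_I\|w\|\le e^{C(1+k_0^4|I|)}\Big(\|w(s)\|+\|g\|_I^*\log Q+Q^{-1/2}\|g\|_\infty+\sup_I\|g'\|\Big).$$

(b) Let $M=N^{200}$, $\mathcal H=\Pi_ML^2$ and $J=[0,\tau]$ with $\tau\le1$. Suppose that $\|V\|_\infty\lesssim N^2$ and $\|V\|_J\le2N^{-\delta}$ for a fixed $\delta>0$. Let $S$ be the real-linear propagator on $\mathcal H$ given by $\dot S=\mathbf VS$, $S(0)=\mathrm{Id}$. For large $N$, both $S$ and $S^{-1}$ have norm at most $2$ in $\mathbb A(J)$, with values measured in operator norm.

*Proof.* Let $h$ be a Hilbert-valued function on $J$, let $h_\ell=\int_J\varphi_\ell h$, and let $\mathcal Ih$ be the primitive of $h$ vanishing at the left endpoint. We integrate the Fourier series of $h\mathbf 1_J$ and use Bessel's inequality for $|\ell|>Q$. This gives
$$\|\mathcal Ih\|_{\mathbb A(J)}\lesssim\sum_\ell\frac{\|h_\ell\|}{1+|\ell|}\lesssim\log Q\,\sup_\ell\|h_\ell\|+Q^{-1/2}\|h\|_{L^2(J)} .\tag{2.8}$$
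Moreover $\|\int_J\varphi_\ell\varphi_{\ell'}\mathbf V\|\lesssim\|V\|_J$. Hence the map $y\mapsto\mathcal I(\mathbf Vy)$ on $\mathbb A(J)$ has norm at most
$$C\min\big(\|V\|_J\log Q+Q^{-1/2}\|V\|_\infty,\ |J|^{1/2}\|V\|_\infty\big).$$

For (a), use the first bound with $Q=k^6$ for $k>k_0$, and the second bound for $k\le k_0$. If $k_*$ is large and $|J|\le ck_0^{-4}$, the total norm is at most $1/2$. Solve for $y=U_{-t}w$ on such intervals by a Neumann series, estimate the sources by (2.7) and (2.8), and iterate.

For (b), apply the same argument to operator-valued functions, using Bessel's inequality in the Hilbert–Schmidt norm. This costs a factor $CM^{1/2}$ in the last term of (2.8). With $Q=N^{210}$, the map has norm $O(N^{-\delta}\log N+N^{-3})$. The inverse solves $\frac d{dt}S^{-1}=-S^{-1}\mathbf V$ and is treated in the same way. ∎

## 3. An averaging estimate without filtration

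In this section $u$ solves (2.4) with $u(0)\sim\rho^{N,\theta}$. We keep the notation $M=N^{200}$ and $\mathcal H=\Pi_ML^2$.

**Theorem 4.** Fix $\eta>0$. Uniformly in $\theta\in[0,1]$, $N^\eta\le k\le2N$ and $f\in\mathcal S_k$,
$$\|f(\Lambda u)\|^*\prec k^{-2}.$$

For $f(z)=e^{i\xi\cdot z}$ and constant test functions, this bounds the Fourier transform of the occupation measure, which is the object estimated in [BHK]. Here the field is not Gaussian, and the bound is uniform over all pairs of free waves.

### 3.1. Tensors of free waves

An *index* is a pair $j=(n,\pm)$ with $|n|\le M$. It labels the wave $E_j=(e^{i(nx-\omega_nt)})^\pm$. The indices $(n,+)$ and $(n,-)$ are *opposite*, and the product of their waves is $1$.

A tuple of indices is *reduced* if it contains no opposite pair. Let $\mathcal J_q$ be the set of reduced $q$-tuples, where $\mathcal J_0$ consists of the empty tuple. Put $E_{\mathbf j}=\prod_sE_{j_s}$. Fix $J=[0,\tau]$ with $\tau\le1$, and for $0\le p,q\le3$ define
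$$\mathsf T_{p,q}(F)=\Big(\int_J\int_{\mathbb T}F\,E_{\mathbf i}E_{\mathbf j}\Big)_{\mathbf i\in\mathcal J_p,\ \mathbf j\in\mathcal J_q},\qquad\mathcal N_{p,q}(F)=\sup_{\sigma\in\mathbb Z}\|\mathsf T_{p,q}(e^{i\sigma t}F)\| .$$
Terms with $p=-1$ or $q=-1$ are zero by convention.

**Lemma 5.** For $p,q\le3$ and $\epsilon>0$, we have $\mathcal N_{p,q}(F)\lesssim_\epsilon N^\epsilon\|F\|_\infty$.

*Proof.* By Plancherel's theorem on $[0,2\pi]\times\mathbb T$, it suffices to show that at most $C_\epsilon N^\epsilon$ reduced $q$-tuples share one space-time frequency. For $q\le2$ the number is bounded by a constant.

For $q=3$, fix the signs. Let $\xi$ be the signed sum of the $n_s$, and $\Omega$ the signed sum of their squares. If the signs are $(+,+,-)$, up to order and conjugation, then
$$\xi^2-\Omega=2(n_1-n_3)(n_2-n_3).$$
This is nonzero because the tuple is reduced, so the divisor bound applies. If the signs agree, put $x_s=3n_s-\xi$. Then $x_1^2+x_1x_2+x_2^2$ is a prescribed integer of size $O(M^2)$. A positive integer has at most six times as many such representations as it has divisors. ∎

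**Lemma 6.** Suppose that $\|F\|_{\mathrm{Lip}(J\times\mathbb T)}\le N^{60}$. Then $\|\mathsf T_{p,q}(e^{i\sigma t}F)\|\le N^{-10}$ for $|\sigma|\ge M^5$, and
$$\|F\|_J\lesssim\mathcal N_{1,1}(F)+N^{-10}.$$

*Proof.* If $|\sigma|\ge M^5$, an integration by parts in $t$ bounds each entry by $CN^{60}M^{-5}$. There are $O(M^3)$ rows and columns, which gives the first claim.

Next, regard $F\mathbf 1_J$ as a function on $[0,2\pi]\times\mathbb T$. Let $F'$ be its Fourier truncation to the square in which both frequencies are at most $M/5$ in absolute value. A translation by $h$ changes $F\mathbf 1_J$ by $O(N^{60}|h|^{1/2})$ in $L^2$. Hence $\|F\mathbf 1_J-F'\|_{L^2}\lesssim N^{-40}$, and by Zygmund's inequality we may replace $F\mathbf 1_J$ by $F'$.

Fix $\sigma$ and the signs, and consider the matrix of the bilinear form in the Fourier basis, indexed by $(n,n')\in\mathbb Z^2$. Its part with $|n|,|n'|\le M$ has norm at most $\mathcal N_{1,1}(F)+CN^{-40}$. In the remaining part, a nonzero entry has
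$$|n|,|n'|>\tfrac{4M}5,\qquad|{\pm n\pm n'}|\le\tfrac M5,\qquad|\sigma\mp\omega_n\mp\omega_{n'}|\le\tfrac M5 .$$
In this range, consecutive values of $\omega_n$ differ by more than $M$. So each row and each column has at most one nonzero entry. That entry is a Fourier coefficient of $F\mathbf 1_J$ with spatial frequency at most $M/5$, and is therefore bounded by $\mathcal N_{1,1}(F)$. ∎

Let $B$ be a set of $K$ frequencies in $[-M,M]$. Let $\mathcal B=\{e^{inx},ie^{inx}:n\in B\}$ be the corresponding real orthonormal system. A tuple *avoids* $B$ if none of its frequencies lies in $B$. For a family of matrices, put
$$\|(C_a)\|_\square=\max\Big(\Big\|\sum_aC_aC_a^*\Big\|,\Big\|\sum_aC_a^*C_a\Big\|\Big)^{1/2}.$$

**Lemma 7.** Let $p,q\le2$, and let $R$ be a real-linear operator on $\mathcal H$. Fix a sign, and for $a\in\mathcal B$ let $C_a=\mathsf T_{p,q}\big(F\,(U_tRa)^\pm\big)$. Then
$$\|(C_a)\|_\square\lesssim\|R\|\Big(\mathcal N_{p+1,q}+\mathcal N_{p,q+1}+K^{1/2}\mathcal N_{p-1,q}+K^{1/2}\mathcal N_{p,q-1}\Big)(F).$$
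If each $Ra$ has frequencies in $B$, and the rows and columns are restricted to tuples avoiding $B$, then the last two terms can be omitted.

*Proof.* Write $(U_tRa)^\pm=\sum_j\hat R_{ja}E_j$. Then $\|\hat R\|\lesssim\|R\|$ and $\|\hat R\|_{\rm HS}\lesssim K^{1/2}\|R\|$. The quantity $\|\sum_a C_aC_a^*\|^{1/2}$ is the norm of the map
$$(c_{\mathbf j,a})\mapsto\Big(\int_J\int_{\mathbb T}F\,E_{\mathbf i}\sum_{\mathbf j,a,j}c_{\mathbf j,a}\hat R_{ja}\,E_{\mathbf j}E_j\Big)_{\mathbf i}.$$

The terms for which $(\mathbf j,j)$ is reduced form a combination of the waves indexed by $\mathcal J_{q+1}$. Its coefficients have $\ell^2$ norm at most $\|\hat R\|\,\|c\|$.

In every other term, $j$ is opposite to some $j_s$. Take the first such $s$ and cancel the pair. This leaves a combination of the waves indexed by $\mathcal J_{q-1}$. By Cauchy–Schwarz in $(j_s,a)$, its coefficients have $\ell^2$ norm at most $q\|\hat R\|_{\rm HS}\|c\|$. These terms do not occur under the last assumption of the lemma.

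Transposition gives the bound for $\sum_a C_a^*C_a$. ∎

### 3.2. Integration by parts along the flow

Fix $\eta>0$ and $N^\eta\le k\le2N$. Put $K=\lceil k^2/\log^2N\rceil$, and define five *blocks*
$$B_s=(sK,(s+1)K]\cap\mathbb Z,\qquad s=1,\dots,5 .$$
On each block $\Lambda=1$. Under $\mu$, the contribution of one block to $u(x)$ is an isotropic Gaussian of variance comparable to $1/K$. By (2.2), averaging a function in $\mathcal S_k$ over this contribution leaves $O(e^{-c\log^2N})$.

The next lemma controls the term that comes from the Gibbs density.

**Lemma 8.** For each block $B$, we have $\sup_{[0,T]\times\mathbb T}|L^{-1}\Pi_Bb(\Lambda u)|\prec kK^{-2}$.

*Proof.* By (2.6) and a net argument, it suffices to fix $(t,x)$. By (2.5) we may then take $u\sim\mu$. Let $h$ be the convolution kernel of $L^{-1}\Pi_B$. Summation by parts gives $\|h\|_{L^1}\lesssim K^{-2}\log N$, and also $\|h\|_{L^2}\lesssim K^{-3/2}$.

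The terms $b_{k'}$ with $k'\le k$ are handled by the $L^1$ bound and (2.1). For $k<k'\le2N$, put $K'=\lceil k'^2/\log^2N\rceil$ and condition on all modes outside $(K',2K']$. By (2.2), the conditional mean of $h*b_{k'}(\Lambda u)(x)$ is $O(Ne^{-c\log^2N})$. By Bessel's inequality, its gradient in the remaining standard Gaussians has norm at most
$$CK'^{-1}\|h\|_{L^2}\|Db_{k'}\|_\infty\lesssim K^{-3/2}\log^2N .$$
Apply (2.3), note that $K^{-3/2}\le kK^{-2}$, and sum over the $O(\log N)$ values of $k'$. ∎

**Lemma 9.** Fix $\delta>0$, and suppose that $\|Db(\Lambda u)\|_J\le N^{-\delta}$ with overwhelming probability. Then $\|f(\Lambda u)\|_J\prec k^{-2}$, uniformly in $f\in\mathcal S_k$.

*Proof.* *Step 1: Reduction to a recursion.* For $\nu\in\mathbb N$, let $\mathcal F_\nu$ be the family of random functions $F=f(\Gamma u)$ of the following form. The function $f$ is in $\mathcal S_k$. The multiplier $\Gamma$ equals $\Lambda$ off the blocks, and on each block it is a constant in $[e^{-\nu},1]$. Put
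$$w_{p,q}=K^{(\max(p,q,1)-3)/2}.$$
Let $\kappa_{p,q}$ be the least $\kappa\ge0$ such that, for every $\nu$, the bound $\mathcal N_{p,q}(F)\prec N^\kappa w_{p,q}$ holds uniformly over $\mathcal F_\nu$. By Lemma 5 these numbers are finite, and they vanish when $\max(p,q)=3$. Let $\bar\kappa$ be the largest of them. We shall prove that
$$2\kappa_{p,q}\le\bar\kappa+\kappa',\qquad\kappa':=\max(\kappa_{p+1,q},\kappa_{p,q+1}),\qquad p,q\le2.\tag{3.1}$$

Suppose that $\bar\kappa>0$, and choose a pair $(p,q)$ attaining it with $p+q$ maximal. Then $p,q\le2$ and $\kappa'<\bar\kappa$, which contradicts (3.1). So (3.1) gives $\bar\kappa=0$. Thus $\mathcal N_{1,1}(f(\Lambda u))\prec K^{-1}\prec k^{-2}$, and the lemma follows from (2.6) and Lemma 6.

To prove (3.1), fix $p,q\le2$ and $F=f(\Gamma u)\in\mathcal F_\nu$. By (2.6), Lemma 6 and a union bound, it suffices to estimate $\mathsf T_{p,q}(e^{i\sigma t}F)$ for one $\sigma$, uniformly in $\sigma$.

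Group the rows and the columns according to the blocks their tuples meet. A row and a column together meet at most four of the five blocks. It therefore suffices to estimate the submatrix $Y$ of all tuples avoiding one fixed block $B$. Write
$$\mathbf Y=\mathcal Y(F)=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.$$
The map $\mathcal Y$ is real-linear, and its values are Hermitian matrices of dimension $d\le N^C$.

*Step 2: Integration by parts.* The modes in $\mathcal H$ form a closed system, and everything below depends only on them. Let $P_r$ be the Ornstein–Uhlenbeck semigroup that acts on the modes in $B$ and preserves $\mu$. Its generator is $\sum_{a\in\mathcal B}(\omega_a^{-1}\partial_a^2-u_a\partial_a)$, where $\omega_a$ is the eigenvalue of $L$ on $a$.

Let $G$ be bounded and Lipschitz, and let $H$ be smooth and bounded with bounded derivatives. Under $\rho^{N,\theta}$,
$$\mathbb E[GH]=\mathbb E[G\,P_1H]+\int_0^1\sum_{a\in\mathcal B}\omega_a^{-1}\,\mathbb E\big[\partial_aP_rH\,(\partial_aG-G\,\partial_aW)\big]\,dr.\tag{3.2}$$
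The sum is unchanged if each $a$ is replaced by $U_ta$.

For $H(u)=f(\Gamma u(x))$ we have $P_rH(u)=f_r(\Gamma_ru(x))$. Here $\Gamma_r$ is $\Gamma$ multiplied by $e^{-r}$ on $B$, and $f_r\in\mathcal S_k$ is a Gaussian convolution of $f$. By (2.2), $\|f_1\|_\infty\lesssim e^{-c\log^2N}$, with $c$ depending on $\nu$.

Let $S(t)=U_{-t}D\Psi^{N,\theta}_t(u(0))$. This is the propagator of Lemma 3(b) with $V=Db(\Lambda u)$. Put
$$\chi=\chi_0\big(N^\delta\|Db(\Lambda u)\|_J\big),$$
where $\chi_0:\mathbb R_+\to[0,1]$ is Lipschitz, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. On the support of $\chi$, Lemma 3(b) gives expansions on $J$ of the form
$$S(t)^{-1}=\sum_\ell\varphi_\ell(t)R_\ell,\qquad S(t)=\sum_\ell\varphi_\ell(t)R'_\ell,\qquad\sum_\ell\big(\|R_\ell\|+\|R'_\ell\|\big)\le5.\tag{3.3}$$
As a function of $u(0)$, the cutoff $\chi$ is Lipschitz, and (3.3) gives $\|D\chi\|\le N^C$ almost everywhere. With overwhelming probability, $\chi=1$ and $D\chi=0$.

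Fix an integer $m\ge2$, and let $G=\chi\mathbf Y^{2m-1}$, a function of $u(0)$. Regard it instead as a function of $u(t)$. Its derivative in the direction $U_ta$ is then $DG[S(t)^{-1}a]$, where $DG$ is the derivative with respect to $u(0)$.

Since $u(t)\sim\rho^{N,\theta}$, we can apply (3.2) at each time $t$, with $H=f(\Gamma u(t,x))$. Integrating over $(t,x)\in J\times\mathbb T$ against the waves gives
$$\mathbb E[\chi\operatorname{tr}\mathbf Y^{2m}]=\mathbb E\big[\chi\operatorname{tr}\big(\mathbf Y^{2m-1}\mathcal Y(Z)\big)\big]+\int_0^1\mathbb E\sum_{\ell}\sum_{a\in\mathcal B}\operatorname{tr}\big(DG[R_\ell a]\,\mathbf A^r_{\ell,a}\big)\,dr,\tag{3.4}$$
where
$$Z=f_1(\Gamma_1u)-\int_0^1Df_r(\Gamma_ru)\,\Gamma_rL^{-1}\Pi_Bb(\Lambda u)\,dr,$$
$$\mathbf A^r_{\ell,a}=\omega_a^{-1}\,\mathcal Y\big(\varphi_\ell\,Df_r(\Gamma_ru)\,\Gamma_rU_ta\big).$$

*Step 3: Estimating the terms.* Lemmas 8 and 5 give
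$$\|\mathcal Y(Z)\|\prec k^2K^{-2}\prec K^{-1}\le w_{p,q}.$$
The part of $DG$ containing $D\chi$ is bounded by a power of $N$ and vanishes with overwhelming probability. It contributes $O(N^{-D})$ to (3.4) for every $D$.

The rest of $DG[R_\ell a]$ is $\chi\sum_{i+j=2m-2}\mathbf Y^i\mathbf C_{\ell,a}\mathbf Y^j$, where
$$\mathbf C_{\ell,a}=D\mathbf Y[R_\ell a]=\sum_{\ell'}\mathcal Y\big(\varphi_{\ell'}\,Df(\Gamma u)\,U_t\Gamma R'_{\ell'}R_\ell a\big).$$
Up to a constant factor, the functions $k^{-1}\partial^\pm f(\Gamma u)$ and $k^{-1}\partial^\pm f_r(\Gamma_ru)$ belong to $\mathcal F_{\nu+1}$. Also, $w_{p+1,q}$ and $w_{p,q+1}$ are at most $K^{1/2}w_{p,q}$, while $w_{p-1,q}$ and $w_{p,q-1}$ are at most $w_{p,q}$.

Apply the first part of Lemma 7 to $\mathbf C$, and the second part to $\mathbf A$. Together with (3.3), this gives
$$\|(\mathbf C_{\ell,a})_a\|_\square\lesssim k\|R_\ell\|\,X,\qquad\|(\mathbf A^r_{\ell,a})_a\|_\square\lesssim kK^{-2}X_r .$$
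The random variables $X$ and $X_r$ are sums of the quantities $\mathcal N$ appearing in Lemma 7. They do not depend on $\ell$, they are bounded by $N^C$, and
$$X\prec N^{\bar\kappa}K^{1/2}w_{p,q},\qquad X_r\prec N^{\kappa'}K^{1/2}w_{p,q}.\tag{3.5}$$

For Hermitian matrices and $i+j=2m-2$,
$$\Big|\sum_a\operatorname{tr}(\mathbf Y^i\mathbf C_a\mathbf Y^j\mathbf A_a)\Big|\le2\operatorname{tr}(\mathbf Y^{2m-2})\,\|(\mathbf C_a)\|_\square\,\|(\mathbf A_a)\|_\square .$$
To see this, diagonalize $\mathbf Y$ and use $|\lambda|^i|\lambda'|^j\le\lambda^{2m-2}+\lambda'^{2m-2}$. Then apply Cauchy–Schwarz in $a$ and in the other matrix index.

Put $y=\mathbb E[\chi\operatorname{tr}\mathbf Y^{2m}]^{1/2m}$. Hölder's inequality now turns (3.4) into
$$y^{2m}\lesssim_m y^{2m-1}d^{1/2m}\big\|\,\|\mathcal Y(Z)\|\,\big\|_{L^{2m}}+y^{2m-2}d^{1/m}\,\frac{k^2}{K^2}\int_0^1\|XX_r\|_{L^m}\,dr+N^{-D}.$$
Using (3.5) and $k^2/K\le\log^2N$, we obtain
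$$y\lesssim_{m,\epsilon}N^{C/m+\epsilon}\,N^{(\bar\kappa+\kappa')/2}\,w_{p,q}.$$
Here $m$ is arbitrary, $\|Y\|^{2m}\le\operatorname{tr}\mathbf Y^{2m}$, and $\chi=1$ with overwhelming probability. Markov's inequality therefore gives $\|Y\|\prec N^{(\bar\kappa+\kappa')/2}w_{p,q}$. This proves (3.1). ∎

### 3.3. Proof of Theorem 4

Let $0<\eta'\le\min(\eta,1/10)$ and $\tau_*=N^{-3\eta'}$. Consider the statement
$$\mathsf H(\tau):\qquad\|Db(\Lambda u)\|_J\prec N^{-\eta'\beta}\quad\text{uniformly over intervals with }|J|\le\tau .$$
By stationarity, the position of $J$ is irrelevant. The statement $\mathsf H(N^{-3})$ follows from (2.1) and (2.7).

Assume $\mathsf H(\tau)$, and let $|J|\le\tau':=\min(N^{\eta'\beta/2}\tau,\tau_*)$. By subadditivity, the hypothesis of Lemma 9 holds on $J$ with $\delta=\eta'\beta/4$. Hence
$$\|Db_k(\Lambda u)\|_J\prec k^{-\beta}\le N^{-\eta'\beta}\qquad\text{for }N^{\eta'}\le k\le2N .$$
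The scales $k<N^{\eta'}$ contribute at most $CN^{2\eta'}\tau_*=CN^{-\eta'}$. This proves $\mathsf H(\tau')$. After a number of steps independent of $N$, we reach $\mathsf H(\tau_*)$.

Lemma 9 now gives $\|f(\Lambda u)\|_J\prec k^{-2}$ whenever $|J|\le\tau_*$. Subadditivity and a net of endpoints of mesh $N^{-3}$ give $\|f(\Lambda u)\|^*\prec N^{3\eta'}k^{-2}$. Since $\eta'$ can be taken arbitrarily small, the theorem follows. ∎

## 4. Convergence of the truncated flows

From now on $u_0\sim\mu$. We write $u^{N,\theta}(t)=\Psi^{N,\theta}_tu_0$ and $v^{N,\theta}=\Lambda^{N,\theta}u^{N,\theta}$.

Given $\eta\in(0,1/4]$, let $\mathcal G_N$ be the set of data such that, for all $\theta\in N^{-3}\mathbb Z\cap[0,1]$,
$$\|Db_k(v^{N,\theta})\|^*\le k^{-\beta/2}\qquad(N^\eta\le k\le2N),$$
$$\|b_{2N}(v^{N,\theta})\|^*\le N^{-1-\beta/2},\qquad\sup_{t\le T}\|u^{N,\theta}\|_{H^{1/3}}\le N^{1/3}.$$
By Theorem 4 and (2.6), $\mathcal G_N$ has overwhelming probability. On $\mathcal G_N$, the frequencies of these solutions above $N^{20}$ have $L^2$ norm at most $N^{-6}$.

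We shall repeatedly use the following consequence of (2.7):
$$\|g(v)-g(v')\|^*_I\lesssim\|Dg\|_\infty\sup_I\|v-v'\| .\tag{4.1}$$

**Lemma 10.** There are $k_*$ and $N_*$ with the following property. Let $N\ge N_*$, $u_0\in\mathcal G_N$, $\tau\le T$ and $k_0\ge k_*$, with $k_0^4\tau\le\sqrt{\log N}$. Suppose that
$$\|Db_k(v^N)\|^*_{[0,\tau]}\le2k^{-\beta/2}\qquad\text{for }k_0<k\le N^{1/4}.\tag{4.2}$$
Then $\sup_{t\le\tau}\|u^{2N}(t)-u^N(t)\|\le N^{-1}$.

*Proof.* We omit the superscript $N$. The derivative $w=\partial_\theta u^\theta$ vanishes at time zero and solves
$$i\partial_tw=Lw+\Lambda V\Lambda w+\Lambda b_{2N}(v^\theta)+\big[\Lambda'b(v^\theta)+\Lambda V\Lambda'u^\theta\big].$$
Here $V=Db(v^\theta)$ and $\Lambda'=\Pi_{(2N)^{20}}-\Pi_{N^{20}}$.

Let $m(\theta)=\sup_{t\le\tau}\|\partial_\theta u^\theta\|$, which is continuous in $\theta$. It suffices to show that $m\le2N^{-1}$ on $[0,\theta)$ implies $m(\theta)\le N^{-1}$.

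Let $\theta'$ be the largest point of $N^{-3}\mathbb Z$ not exceeding $\theta$. On $[0,\tau]$ we then have
$$\|u^\theta-u^{\theta'}\|,\ \|v^\theta-v^{\theta'}\|\le3N^{-4},\qquad\|v^\theta-v^0\|\le3N^{-1}.$$
Use (4.1) to compare $v^\theta$ with $v^{\theta'}$ when $k>N^{1/4}$, and with $v^0$ when $k\le N^{1/4}$. In both cases the error in $Db_k$ is $O(k^{-1})$. So $V$ satisfies the hypothesis of Lemma 3(a), with a fixed $C_0$.

In the same way, $\|b_{2N}(v^\theta)\|^*_{[0,\tau]}\lesssim N^{-1-\beta/2}$. Since $b$ is $CN^2$-Lipschitz, we have $\|b(v^{\theta'})\|_{H^{1/3}}\lesssim N^{7/3}$. It follows that the bracket is $O(N^{-2})$ in $L^2$.

Lemma 3(a) with $Q=N^6$ now gives
$$m(\theta)\lesssim e^{C\sqrt{\log N}}\,N^{-1-\beta/2}\log N,$$
which is at most $N^{-1}$ for large $N$. ∎

Theorem 4 covers only scales $k\ge N^\eta$, whereas (4.2) concerns much lower ones. We now remove this restriction.

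**Theorem 11.** For all $\epsilon,D>0$, uniformly in $2\le k\le N$ and $f\in\mathcal S_k$,
$$\mu\big(\|f(v^N)\|^*>k^{-2+\epsilon}\big)\lesssim_{\epsilon,D}k^{-D}.$$

*Proof.* We may assume that $k$ is large and $\epsilon<1$. Put $N_0=k^4$. For $N\le N_0$ the claim follows from Theorem 4.

Let $N>N_0$. Choose $\eta=\epsilon/64$, $k_0=N_0^\eta$ and $\tau=N_0^{-4\eta}$. The set $\mathcal G=\bigcap_{N'\ge N_0}\mathcal G_{N'}$ has complement of measure $O(k^{-D})$ for every $D$. We claim that on $\mathcal G$
$$\sup_{t\le\tau}\|u^{2N'}-u^{N'}\|\le1/N'\qquad\text{for all }N'\ge N_0 .$$

We argue by induction on $N'$. Let $k_0<k'\le N'^{1/4}$, and put $N''=\max(N_0,k'^4)\le N'$. Then $k'\ge N''^{\eta}$, so $\|Db_{k'}(v^{N''})\|^*\le k'^{-\beta/2}$ on $\mathcal G$. By the induction hypothesis, on $[0,\tau]$
$$\|v^{N'}-v^{N''}\|\le3/N''\le3k'^{-4}.$$
Thus (4.1) gives (4.2) at level $N'$. Since $k_0^4\tau=1$, Lemma 10 proves the claim.

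In particular, $\|v^N-v^{N_0}\|\le3k^{-4}$ on $[0,\tau]$. By (4.1) and Theorem 4 at level $N_0$, we have $\|f(v^N)\|^*_{[0,\tau]}\le k^{-2+\epsilon/2}$ outside a set of measure $O(k^{-D})$, for every $D$. By (2.5) the same holds on each interval $[j\tau,(j+1)\tau]$. Now sum over the $O(k^{\epsilon/4})$ such intervals that cover $[0,T]$. ∎

**Corollary 12.** For $\mu$-almost every $u_0$, the functions $u^N$ converge in $C([0,T];L^2)$ to a limit $u$, and
$$\mu\Big(\sup_{t\le T}\|u-u^N\|>2/N\Big)\lesssim(\log N)^{-2}.\tag{4.3}$$

*Proof.* Apply Lemma 10 with $\eta=1/4$, $\tau=T$ and $k_0=(\log N)^{1/10}$. By Theorem 11, condition (4.2) fails with probability at most $C\sum_{k>k_0}k^{-30}\lesssim(\log N)^{-3}$. Sum over dyadic $N$ and apply the Borel–Cantelli lemma. ∎

Negative times are covered by the symmetry $u(t)\mapsto\bar u(-t)$, which preserves $\mu$ and replaces $\Phi(z)$ by $\Phi(\bar z)$. We set $\Psi_tu_0=u(t)$ for $t\in\mathbb R$.

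## 5. Applications to regularization by random data

### 5.1. The flow for Hölder potentials

**Theorem 13.** Let $\beta\in(0,1)$ and $[\Phi]_\beta<\infty$. The maps $\Psi_t$, defined $\mu$-almost everywhere, have the following properties.

(i) For $\mu$-almost every $u_0$, the function $u(t)=\Psi_tu_0$ belongs to $C(\mathbb R;L^2)$ and satisfies
$$u(t)=U_tu_0-i\lim_{N\to\infty}\int_0^tU_{t-s}\nabla\Phi_{\le N}(u(s))\,ds,$$
with convergence in $L^2$, locally uniformly in $t$. If $\Phi$ is Lipschitz, the limit equals $\int_0^tU_{t-s}\nabla\Phi(u(s))\,ds$ almost surely, for any bounded Borel version of $\nabla\Phi$.

(ii) Suppose that $\sup_n[\Phi^n]_\beta<\infty$ and $\Phi^n\to\Phi$ pointwise. Then the corresponding solutions converge in $\mu$-probability in $C([-T,T];L^2)$, for every $T$. If $\nabla\Phi^n$ is Lipschitz, the solution for $\Phi^n$ is the classical one. In particular, all mollifications of (1.1) converge to $\Psi$.

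(iii) The Gibbs measure $\rho\propto\exp(-\int_{\mathbb T}\Phi(u)\,dx)\,\mu$ is invariant under $\Psi_t$. For all $s,t$, we have $\Psi_t\circ\Psi_s=\Psi_{t+s}$ almost everywhere.

*Proof.* We begin with (iii). By dominated convergence, the densities of $\rho^N$ converge in $L^1(\mu)$ to the density of $\rho$. Together with Corollary 12, this gives invariance. As in (2.5), it follows that $\mu(\Psi_t\in E)\lesssim\mu(E)^{1/4}$.

For the group law, start from $\Psi^N_{t+s}=\Psi^N_t\circ\Psi^N_s$. By (4.3) and (2.5), replacing $\Psi_t^N$ by the continuous map $\Psi^{N'}_t$ causes an error that tends to zero in probability as $N'\to\infty$, uniformly in $N\ge N'$. Let $N\to\infty$, and then $N'\to\infty$.

For (i), Theorem 11 gives $\|b_k(v^N)\|^*\le k^{-1}$ outside a set of measure $O(k^{-1})$, uniformly in $N\ge k$. By (4.1) and Fatou's lemma, the same holds with $u$ in place of $v^N$. The series $\sum_k\int_0^tU_{t-s}b_k(u)\,ds$ therefore converges almost surely, uniformly on $[0,T]$.

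In the Duhamel formula for $u^N$, the terms with $k\le k_1$ converge as $N\to\infty$. The remaining terms contribute $O(k_1^{-1})$ outside a set of measure $O(k_1^{-1})$, uniformly in $N$. This proves the equation.

If $\Phi$ is Lipschitz, then $\nabla\Phi_{\le N}\to\nabla\Phi$ boundedly and Lebesgue-almost everywhere. The law of $u(s)$ is absolutely continuous with respect to $\mu$, so $u(s,x)$ has a density. Dominated convergence identifies the limit.

For (ii), fix $N$. The functions $\nabla\Phi^n_{\le N}$ converge locally uniformly and have uniformly bounded derivatives. Hence the truncated flows converge for every datum. The bound (4.3) is uniform in $n$, so the limits converge in probability. If $\nabla\Phi^n$ is Lipschitz, it is also bounded, and (i) and Gronwall's lemma identify the solution with the classical one. ∎

### 5.2. Uniqueness for bounded measurable nonlinearities

When $\Phi$ is Lipschitz, the equation makes sense without any approximation, and the flow has an intrinsic characterization.

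**Theorem 14.** Let $\Phi$ be Lipschitz, and let $b$ be a bounded Borel version of $\nabla\Phi$. Let $\tilde u$ be a random element of $C([0,T];L^2)$, on any probability space, such that almost surely
$$\tilde u(t)=U_t\tilde u(0)-i\int_0^tU_{t-s}b(\tilde u(s))\,ds,\qquad0\le t\le T .$$
Suppose that the laws of $\tilde u(t)$, $0\le t\le T$, are dominated. Then almost surely $\tilde u(t)=\Psi_t\tilde u(0)$ for all $t\le T$.

By Theorem 13, such a solution exists for every dominated initial law. The proof of uniqueness uses a short-time estimate for free waves.

**Lemma 15.** Let $z(t)=U_tu_0$ with $u_0\sim\mu$. For $f\in\mathcal S_k$, $|J|\le k^{-2}$ and $m<\infty$,
$$\Big\|\int_JU_{-t}f(z(t))\,dt\Big\|_{L^m(\mu;L^2)}\lesssim_{m,\epsilon}k^{-3+\epsilon}.$$

*Proof.* We may assume that $k$ is large. Put $K=\lceil k^2/\log^2k\rceil$. Every integer is at distance at least $K$ from $(K,2K]$ or from $(5K,6K]$. So we may fix one of these sets, call it $B$, and keep only the output frequencies $n'$ at distance at least $K$ from $B$.

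By (2.2), the conditional mean given the modes outside $B$ is $O(e^{-c\log^2k})$. Write $e_n=e^{i(nx-\omega_nt)}$. The squared norm of the gradient in (2.3) is at most
$$CK^{-2}\sum_\pm\sum_{n\in B}\sum_{n'}\Big|\int_J\int_{\mathbb T}\partial^\pm f(z)\,e_n^\pm\,\overline{e_{n'}}\Big|^2 .\tag{5.1}$$

Fix the sign and the spatial frequency of $e_n^\pm\overline{e_{n'}}$. Since $|n-n'|\ge K$, the temporal frequencies of these waves are $K$-separated, and each occurs at most twice. For $K$-separated numbers $\lambda_j$, the large sieve inequality [MV] states that
$$\sum_j\Big|\int_Jg\,e^{i\lambda_jt}\,dt\Big|^2\lesssim(|J|+K^{-1})\int_J|g|^2\,dt .$$
By Plancherel's theorem in $x$, the expression (5.1) is therefore at most $CK^{-2}(|J|+K^{-1})k^2|J|\lesssim K^{-3}$. ∎

*Proof of Theorem 14.* Here $\|D^mb_k\|_\infty\lesssim k^m$, and we use the earlier results with $\beta=1/2$. Put $\Lambda=\Lambda^N$.

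*Step 1: The local error.* Let $J=[s,s']$ with $|J|\le k^{-2}$. On $J$ we have $\|\tilde u(t)-U_{t-s}\tilde u(s)\|\lesssim k^{-2}$. Lemma 15 and domination therefore give
$$\Big\|\int_JU_{-t}b_k(\tilde u)\,dt\Big\|_{L^m(\Omega;L^2)}\lesssim k^{-3+\epsilon}+k\,k^{-2}|J|\lesssim k^{-3+\epsilon}.$$

Now let $|J|\le N^{-2}$ and $k>N$. Split $J$ into $(k/N)^2$ pieces and sum over $k$. By domination, $b(\tilde u)=\sum_kb_k(\tilde u)$ almost everywhere. So the corresponding integral of $(b-b_{\le N})(\tilde u)$ is $O(N^{-3+\epsilon})$ in $L^m$. Moreover,
$$\|b_{\le N}(\tilde u)-\Lambda b_{\le N}(\Lambda\tilde u)\|\lesssim N^{-5}(1+\|\tilde u\|_{H^{1/3}}).$$
Since $b_{\le N}$ is $CN$-Lipschitz, Gronwall's lemma in $L^m(\Omega;L^2)$ gives
$$\|\tilde u(s+N^{-2})-\Psi^N_{N^{-2}}\tilde u(s)\|\prec N^{-3}.$$

*Step 2: Adding up the errors.* Let $s_l=lN^{-2}$, and let $u^l(t)=\Psi^N_{t-s_l}\tilde u(s_l)$ for $s_l\le t\le T$. Put $k_0=(\log N)^{1/10}$. By Step 1, Theorems 4 and 11, and domination, the following hold with probability tending to one:

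- $\|u^{l+1}(s_{l+1})-u^l(s_{l+1})\|\le N^{-3+1/20}$ for all $l$;
- $\|Db_k(\Lambda u^l)\|^*_{[s_l,T]}\le k^{-1/4}$ for all $l$ and $N^{1/4}<k\le N$;
- $\|Db_k(\Lambda u^0)\|^*\le k^{-1/4}$ for $k_0<k\le N^{1/4}$.

On this event, we show by induction on $l$ that $w=u^{l+1}-u^l$ satisfies $\|w\|\le N^{-3+1/10}$ on $[s_{l+1},T]$. The induction hypothesis gives $\|u^l-u^0\|\le TN^{-9/10}$ on $[s_l,T]$. The function $w$ solves
$$i\partial_tw=Lw+\Lambda\sum_{k\le N}V_k\,\Lambda w,\qquad V_k=\int_0^1Db_k(\Lambda u^l+r\Lambda w)\,dr .$$

Let $I$ be the maximal interval starting at $s_{l+1}$ on which $\|w\|\le N^{-5/2}$. Use (4.1) to compare with $u^l$ when $k>N^{1/4}$, and with $u^0$ when $k\le N^{1/4}$. This gives $\|V_k\|_I^*\lesssim k^{-1/4}$ for $k>k_0$. By Lemma 3(a), on $I$ we have
$$\|w\|\le e^{C\sqrt{\log N}}N^{-3+1/20}\le N^{-3+1/10}.$$
Hence $I=[s_{l+1},T]$, and the induction closes.

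It follows that $\|\tilde u(s_l)-\Psi^N_{s_l}\tilde u(0)\|\le TN^{-9/10}$ for all $l$, with probability tending to one. Letting $N\to\infty$ gives $\tilde u(t)=\Psi_t\tilde u(0)$ almost surely at every dyadic time $t$. Continuity gives the identity at all times. ∎

### 5.3. Small random perturbations of a given datum

**Corollary 16.** Let $[\Phi]_\beta<\infty$, $\phi\in H^1(\mathbb T)$, $\varepsilon>0$ and $X\sim\mu$. With datum $\phi+\varepsilon X$, the mollified equations converge in probability to a global solution $u$, in the sense of Theorem 13(i). The limit does not depend on the mollifier. If $\Phi$ is Lipschitz, $u$ is the only solution for which the laws of $\varepsilon^{-1}u(t)$ are dominated on bounded time intervals.

*Proof.* The function $\varepsilon^{-1}u$ solves the same equation with potential $\varepsilon^{-2}\Phi(\varepsilon\,\cdot)$ and datum $\varepsilon^{-1}\phi+X$. By the Cameron–Martin theorem, used in the same way in [OQ], the law of this datum has a density in $L^2(\mu)$. Theorems 13 and 14 apply. ∎

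**Example 17.** Let $\Phi\in C^{3/2}$ be compactly supported, with $\Phi(x+iy)=-|x|^{3/2}-x^2/2$ near the origin. For small $t\ge0$, the two spatially constant functions
$$u=0\qquad\text{and}\qquad u=\frac{t^4}{64}+\frac{it^3}{16}$$
both solve the equation with datum $0$. By Corollary 16, an arbitrarily small Brownian perturbation of this datum has a unique dominated solution.

## 6. Further perspectives and concluding remarks

The range $\nabla\Phi\in C^\alpha$, $\alpha>-1$, equals the Catellier–Gubinelli range for $H=1/4$, which is the time regularity of the free solution. Heuristically, it is also the limit of any argument based on linearization. The operator in Theorem 4 behaves like a random $k^2\times k^2$ matrix with entries of size $k^{-3}$, so at $\beta=0$ every scale would contribute an amount of order one. We have not proved that the theorem fails for potentials that are not Hölder continuous.

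Theorem 14 compares solutions with dominated laws. Whether uniqueness holds among all solutions, for almost every datum, remains open. When $\Phi$ is not Lipschitz, our uniqueness statement is that of Theorem 13(ii): the flow is the unique continuous extension of the classical one.

The Hamiltonian structure enters through the invariant measure, which makes (3.2) available at every time. It takes the place of the filtration in stochastic sewing. Non-Hamiltonian nonlinearities, or Gaussian data of other regularities, would require a quantitative form of quasi-invariance instead.
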